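\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\newlist{paragraphlist}{enumerate}{1}
\setlist[paragraphlist,1]{leftmargin=*,label={\bfseries \arabic*}}

\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\ZZ{\mathbb{Z}}
\def\FF{\mathbb{F}}
\def\ck{\mathcal{K}}
\def\cl{\mathcal{L}}
\def\cn{\mathcal{N}}
\def\co{\mathcal{O}}
\def\cz{\mathcal{Z}}
\def\eps{\varepsilon}
\def\MV{\mathrm{MV}}
\def\vol{\mathrm{vol}}
\def\Kl{\mathrm{Kl}}
\def\spn{\operatorname{span}}
\def\conv{\operatorname{conv}}
\def\VAL{\mathbf{Val}}
\def\qed{ Q.E.D. }

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Convex bodies, mixed volumes, and Hodge--Riemann relations over non-Archimedean fields.}
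\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The non-Archimedean analogue $Val^\infty(V)$ of the algebra of even valuations, due to Alesker and Bernstein, is now known to be a K\"ahler package. Its elements, however, have had no interpretation as valuations on any class of sets.

We construct convex bodies and mixed volumes over an arbitrary non-Archimedean field. We prove the Alexandrov--Fenchel inequality, the mixed hard Lefschetz theorem and Hodge--Riemann relations in all degrees for polytopes, and analogues of the theorems of McMullen and Hadwiger on valuations. Over a local field, $Val^\infty(V)$ is a direct summand of the space of smooth valuations on these bodies, and its product and convolution are given by the same geometric formulas as over $\RR$. These results rest on a K\"ahler package which we attach to an arbitrary valuated matroid.
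\end{abstract}

\tableofcontents

\section{Introduction}\label{S:intro}
\begin{paragraphlist}

\item Convex geometry over $\RR$ is the source of two K\"ahler packages: McMullen's algebra of polytopes \cite{mcmullen-89,mcmullen-93} and the algebra of smooth translation-invariant valuations \cite{bkw}. Both are built from convex bodies and their mixed volumes. In both, the Hodge--Riemann relations in degree 1 give the Alexandrov--Fenchel inequality.

In the non-Archimedean setting, only the even part of the second algebra has had an analogue. It is defined in terms of representations of the general linear group, and it comes without convex bodies. The purpose of this paper is to supply the underlying geometry. The main results are Theorems \ref{T:mixed}--\ref{T:matroid}. We first fix terminology and recall what is known.

\item Let $A=A^0\oplus\dots\oplus A^n$ be a commutative graded $\RR$-algebra with $A^0=\RR$. Let $\deg\colon A^n\to\RR$ be a linear functional, and let $\ck\subset A^1$ be a non-empty convex cone. We call $(A,\ck)$ a \emph{K\"ahler package} if the following hold for all $k\le n/2$ and all $\ell_0,\dots,\ell_{n-2k}\in\ck$.
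\begin{itemize}
\item Poincar\'e duality: the pairing $\deg(ab)$ between $A^k$ and $A^{n-k}$ is non-degenerate.
\item Mixed hard Lefschetz property: multiplication by $\ell_1\cdots\ell_{n-2k}$ is an isomorphism $A^k\to A^{n-k}$.
\item Mixed Hodge--Riemann relations: if $0\ne a\in A^k$ and $a\,\ell_0\ell_1\cdots\ell_{n-2k}=0$, then
$$(-1)^k\deg(a^2\,\ell_1\cdots\ell_{n-2k})>0.$$
\end{itemize}

\item Let $V$ be an $n$-dimensional vector space over a non-Archimedean local field. Following Alesker and Bernstein \cite{alesker-bernstein}, let $Val_i^\infty(V)$ be the space of smooth sections of the line bundle over the Grassmannian $Gr_i^V$ whose fiber over $M$ consists of the complex Lebesgue measures on $M$. It is an irreducible $GL(V)$-module. Continuous sections form the space $Val_i(V)$.

Alesker \cite{alesker-non-arch} equipped $Val^\infty(V)=\oplus_i Val^\infty_i(V)$ with a product, a convolution, and a Fourier transform. In \cite{alesker-towards} he conjectured the mixed hard Lefschetz property and the mixed Hodge--Riemann relations for this algebra, and proved the non-mixed relations in degree 1. The conjecture was settled in \cite{alesker-mixed}.

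The analogy with the real case has remained formal. As pointed out at the beginning of \cite{alesker-non-arch}, no interpretation of the elements of $Val^\infty(V)$ as measures was available. Accordingly, there was no analogue of a general convex body, of a polytope, or of an odd valuation.

\item Let us define the bodies. Let $\FF$ be any field with a non-Archimedean absolute value, and let $V$ be an $n$-dimensional vector space over $\FF$. Denote by $\cn(V)$ the set of ultrametric seminorms on $V$, i.e., of functions $N\colon V\to\RR_{\ge0}$ with
$$N(cv)=|c|N(v),\qquad N(v+v')\le\max\{N(v),N(v')\}.$$
Fix a basis $\mathbf e_1,\dots,\mathbf e_n$ of $V$ and put $\|N\|=\max_iN(\mathbf e_i)$. Homogeneous functions on $\cn(V)$ are given the topology of uniform convergence on $\{\|N\|\le1\}$. It does not depend on the basis.

The \emph{segment} of a vector $v\in V$ is the function $[v]\colon N\mapsto N(v)$. Finite non-negative combinations of segments are called \emph{zonotopes}, and their limits \emph{zonoids}. Zonoids form a closed convex cone $\cz(V)$ in a real Banach space.

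\begin{definition}\label{D:body}
A \emph{convex body} in $V$ is a non-empty compact convex subset $K\subset\cz(V)$. Its \emph{support function} is
$$h_K(N)=\max_{z\in K}z(N).$$
A \emph{polytope} is the convex hull of finitely many zonotopes.
\end{definition}

Bodies with the same support function are called equivalent, and convergence of bodies means convergence of support functions. Polytopes are dense. Minkowski addition and dilation are defined as usual, and a zonoid is regarded as a one-point body. A linear map $T$ acts on bodies by $[v]\mapsto[Tv]$, so that $h_{TK}(N)=h_K(N\circ T)$.

For comparison, take $\FF=\RR$ and let $N$ run over the absolute values of linear functionals. Then $[v]$ is the support function of the segment from $-v$ to $v$, and the equivalence classes of bodies are exactly the origin-symmetric convex bodies.

\begin{definition}\label{D:valuation}
A \emph{valuation} is a continuous $\CC$-valued function $\phi$ on convex bodies in $V$ such that:
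\begin{enumerate}
\item $\phi(K\cup K')+\phi(K\cap K')=\phi(K)+\phi(K')$ whenever $K\cup K'$ is convex;
\item for fixed $v\ne0$ and $s\ge0$, the difference $\phi(K+s[v])-\phi(K)$ depends only on the equivalence class of the image of $K$ in $V/\FF v$.
\end{enumerate}
The space of valuations is denoted by $\VAL(V)$. Its subspace of $i$-homogeneous valuations is denoted by $\VAL_i(V)$.
\end{definition}

The second condition replaces translation invariance, which has no meaning for symmetric bodies. Over $\RR$ it holds for mixed volumes, and hence, by \cite{alesker-01}, for all continuous translation-invariant valuations.

\item Let us state the results. Fix a non-zero $n$-form $\det$ on $V$.

\begin{theorem}\label{T:mixed}
There is a symmetric, continuous, Minkowski multilinear function $\MV(K_1,\dots,K_n)\ge0$ of $n$ convex bodies in $V$ with the following properties.
\begin{enumerate}
\item It is monotone in each support function $h_{K_j}$, and
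$$n!\,\MV([v_1],\dots,[v_n])=|\det(v_1,\dots,v_n)|.$$
\item Let $v\neq 0$, let $p\colon V\to V/\FF v$ be the projection, and equip $V/\FF v$ with the form $\det(v,\cdot)$. Then
$$n\,\MV([v],K_2,\dots,K_n)=\MV(pK_2,\dots,pK_n).$$
\item $K\mapsto\MV(K[i],K_{i+1},\dots,K_n)$ is a valuation. Here $K[i]$ means $i$ copies of $K$.
\item For $n\ge2$ the Alexandrov--Fenchel inequality holds:
$$\MV(K_1,K_2,K_3,\dots,K_n)^2\ge\MV(K_1,K_1,K_3,\dots,K_n)\,\MV(K_2,K_2,K_3,\dots,K_n).$$
\end{enumerate}
\end{theorem}

Put $\vol(K)=\MV(K[n])$. Let $\cl(V)$ be the real span of the support functions of polytopes. Then $n!\,\MV$ defines a linear functional $\deg$ on $\mathrm{Sym}^n\cl(V)$, which we extend by zero to other degrees. The \emph{polytope algebra} $\Pi(V)$ is the quotient of $\mathrm{Sym}\,\cl(V)$ by the ideal of all $a$ such that $\deg(ab)=0$ for every $b$. The next result is the analogue of McMullen's theorem \cite{mcmullen-93}.

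\begin{theorem}\label{T:polytope}
Let $K_1,\dots,K_r$ be polytopes in $V$. There exist a finite-dimensional graded subalgebra $A\subset\Pi(V)$ and an open convex cone $\ck\subset A^1$, consisting of classes of polytopes, such that $(A,\ck)$ is a K\"ahler package and the classes of $K_1,\dots,K_r$ lie in the closure of $\ck$.
\end{theorem}

As in the real case, $\ck$ consists of the simple polytopes of a fixed type, and they generate $A$; see Section \ref{S:polytope}.

\begin{theorem}\label{T:hadwiger}
\begin{enumerate}
\item $\VAL(V)=\oplus_{i=0}^n\VAL_i(V)$.
\item $\VAL_n(V)$ is spanned by $\vol$.
\item On any finite set of polytopes, a valuation coincides with a linear combination of the valuations from Theorem \ref{T:mixed}(3).
\end{enumerate}
\end{theorem}

Parts 1 and 2 are analogues of McMullen's decomposition and of Hadwiger's characterization of volume; see \cite{schneider}, Ch. 6. Part 2 shows that our mixed volume is the only possible one.

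\item Now let $\FF$ be a local field with its normalized absolute value and ring of integers $\co$. By Theorem \ref{T:hadwiger}(2), the restriction of $\phi\in\VAL_i(V)$ to the bodies in an $i$-dimensional subspace is a multiple of the volume. Hence there is a $GL(V)$-equivariant map
$$\Kl\colon\VAL_i(V)\to Val_i(V),\qquad(\Kl\,\phi)(\co v_1+\dots+\co v_i)=\phi([v_1]+\dots+[v_i]).$$
Over $\RR$ this is Klain's map \cite{klain}, whose kernel consists of the odd valuations.

Let $\VAL^\infty(V)$ be the space of valuations with open stabilizer in $GL(V)$. A zonoid is called \emph{smooth} if it equals $\int_V[v]\,dm(v)$ for a measure $m\ge0$ with locally constant, compactly supported density. For such a zonoid $Z$ put $\phi_Z(K)=\vol(K+Z)$.

\begin{theorem}\label{T:comparison}
The map $\Kl$ restricts to an isomorphism from the span of the valuations $\phi_Z$ onto $Val^\infty(V)$. Identifying these two spaces, one has
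$$\VAL^\infty(V)=Val^\infty(V)\oplus\bigl(\ker\Kl\cap\VAL^\infty(V)\bigr).$$
The convolution and the product of \cite{alesker-non-arch} are given by
$$\phi_Z\ast\phi_{Z'}=\phi_{Z+Z'},\qquad(\phi_Z\cdot\phi_{Z'})(K)=\vol_{V\times V}(\Delta K+j_1Z+j_2Z'),$$
where $\Delta,j_1,j_2\colon V\to V\times V$ are the diagonal and the two coordinate imbeddings.
\end{theorem}

These are the formulas by which Bernig and Fu \cite{bernig-fu} and Alesker \cite{alesker-04} defined the two operations over $\RR$. Thus $Val^\infty(V)$ plays exactly the role of the even valuations on our bodies. The odd part is non-zero for $n\ge2$; see Remark \ref{R:odd}.

\item All of the above is deduced from a combinatorial theorem. A \emph{valuated matroid} \cite{dress-wenzel} of rank $d$ on a finite set $E$ is, in multiplicative notation, a non-zero function $\mu\ge0$ on the $d$-subsets of $E$ such that
\begin{equation}\label{E:exchange}
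\mu(B)\mu(B')\le\max_{b\in B}\ \mu(B-b+g)\,\mu(B'-g+b)\qquad\text{for all }B,B'\text{ and }g\in B'.
\end{equation}
Here $\mu$ of a list with a repeated element is 0. Sets $B$ with $\mu(B)>0$ are called bases. The basic example is $\mu(B)=|\det(v_b)_{b\in B}|$ for a spanning family $(v_e)_{e\in E}$ in $V$.

Write $t^+=\max\{t,0\}$. For a basis $B$ define
$$c_B(g,b)=\frac{\mu(B-b+g)}{\mu(B)},\qquad X_B=\Bigl\{w\in\RR^E\ \Big|\ w_g=\max_{b\in B}c_B(g,b)\,w_b^+\ \text{ for all }g\notin B\Bigr\}.$$
(An empty maximum is 0.) Let $X_\mu$ be the union of the sets $X_B$. The notions in the next theorem are recalled in Section \ref{S:fans}.

\begin{theorem}\label{T:matroid}
For every valuated matroid $\mu$, the set $X_\mu$ is a tropical cycle of dimension $d$ on which the functions $y_e(w)=w_e^+$ satisfy
$$\deg(y_{e_1}\cdots y_{e_d})=\mu(e_1,\dots,e_d).$$
The Chow ring of any projective simplicial fan with support $X_\mu$, together with its cone of strictly convex functions, is a K\"ahler package.
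\end{theorem}

\item Let us compare these results with earlier ones. If $\mu$ takes only the values 0 and 1, then $-X_\mu$ is the support of the augmented Bergman fan. In this case Theorem \ref{T:matroid} is due, for rational fans, to Adiprasito, Huh, and Katz \cite{ahk}, Braden, Huh, Matherne, Proudfoot, and Wang \cite{bhmpw}, and Ardila, Denham, and Huh \cite{adh}.

For general $\mu$, Br\"and\'en and Huh (\cite{branden-huh}, Theorem 3.14) proved that the polynomial $\sum_B\mu(B)\prod_{b\in B}t_b$ is Lorentzian. This is a form of the Hodge--Riemann relations in degree 1 on the span of the $y_e$, and it gives Theorem \ref{T:mixed}(4) for zonoids. The theorem of \cite{alesker-mixed} concerns, in our language, smooth zonoids. We neither use nor reprove it. It is related to Theorem \ref{T:polytope} as the even part of \cite{bkw} is related to \cite{mcmullen-93}. We do not prove Hodge--Riemann relations for the whole of $\VAL^\infty(V)$.

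\item The proof starts from the following observation. The tropical linear space of $\mu$ \cite{speyer} is a polyhedral complex whose cells are cut out by inequalities $u_e-u_f\le c$. Therefore its image under the coordinatewise \emph{exponential} is again polyhedral, and is in fact a fan. This fan is the positive part of $X_\mu$, and it is balanced for weights which record the numbers $\mu(B)$. Applied to the space of seminorms, this means that we use the values $N(v)$ as linear coordinates, rather than their logarithms, which give the affine structure of the Bruhat--Tits building \cite{goldman-iwahori,battistella}. Cones in these coordinates also occur in the compactification of moduli of Drinfeld modules \cite{fks}.

Deletion and contraction exhibit $X_\mu$ as an iterated tropical modification, as in Shaw's treatment of matroid fans \cite{shaw}. For rational fans, the K\"ahler package depends only on the support \cite{adh} and is preserved by modifications \cite{amini-piquerez}. Our fans need not be rational, so we prove real versions of both facts in Section \ref{S:lefschetz}. Theorem \ref{T:matroid} is proved in Section \ref{S:matroid}, and Theorems \ref{T:mixed}--\ref{T:comparison} in Sections \ref{S:mixed}--\ref{S:comparison}. In Section \ref{S:carlitz} we show that over $\FF_q((1/T))$ our mixed volumes count solutions of equations, as in the Bernstein--Kushnirenko theorem.

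\end{paragraphlist}

\section{Reminder on tropical fans.}\label{S:fans}
\begin{paragraphlist}

\item The facts in this section are standard; see \cite{ahk}, \S 5, \cite{adh}, \S 5, and \cite{allermann-rau}. They are usually stated for rational fans, but they are statements in linear algebra and need no lattice; cf. \cite{ross}.

Let $W$ be a finite-dimensional real vector space. Fans in $W$ are finite and consist of pointed polyhedral cones. A \emph{$k$-weight} on a fan $\Sigma$ assigns to each oriented $k$-dimensional cone $\sigma$ a $k$-vector $\omega_\sigma\in\wedge^k\spn\sigma$ which changes sign with the orientation. It must satisfy the balancing condition
$$\sum_{\sigma\supset\tau}\omega_\sigma=0$$
for each $(k-1)$-dimensional cone $\tau$, where the $\sigma$ are oriented so as to induce the same orientation on $\tau$. The weight is positive at $\sigma$ if $\omega_\sigma$ defines the given orientation.

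A \emph{tropical fan} is a fan of pure dimension $d$ with an everywhere positive $d$-weight. Weights pass to subdivisions. By the balancing condition, the $d$-weight passes to any other fan with the same support. The support together with this weight is called a \emph{tropical cycle}.

\item Let $\Sigma$ be a simplicial tropical fan. Choose a generator $u_\rho$ of each ray $\rho$. Let $x_\rho$ be the function, linear on each cone, which equals 1 on $u_\rho$ and 0 on the other rays. The algebra of functions generated by the $x_\rho$ is the Stanley--Reisner ring of $\Sigma$: its relations are the products of rays not lying in a common cone. Its quotient by the ideal generated by $W^*$ is the \emph{Chow ring} $A(\Sigma)$.

The space $A^k(\Sigma)$ is spanned by the monomials $x_\sigma=\prod_{\rho\subset\sigma}x_\rho$ with $\dim\sigma=k$. Its dual is the space of $k$-weights. Namely, $\omega$ acts by $x_\sigma\mapsto m_\sigma$, where $\omega_\sigma=m_\sigma\bigwedge_{\rho\subset\sigma}u_\rho$ and the wedge is positively oriented. In particular the given $d$-weight defines $\deg\colon A^d(\Sigma)\to\RR$.

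For a function $h$ linear on the cones, the functional $a\mapsto\omega(ha)$ is a $(k-1)$-weight $h\cdot\omega$. It is given by
\begin{equation}\label{E:divisor}
m_\tau=\sum_{\sigma\supset\tau}m_\sigma\,(h-\lambda)(u_{\sigma\setminus\tau}),
\end{equation}
where $\lambda\in W^*$ agrees with $h$ on $\tau$, and $u_{\sigma\setminus\tau}$ is the generator of $\sigma$ outside $\tau$. If $h$ extends to a convex function on $W$, one can take $\lambda\le h$. Hence in this case $\omega\ge0$ implies $h\cdot\omega\ge0$.

Formula (\ref{E:divisor}) commutes with subdivision. Consequently, for a simplicial subdivision $\Sigma'$, the natural map $A(\Sigma)\to A(\Sigma')$ is injective and preserves $\deg$. Thus $\deg(h_1\cdots h_d)$ is defined for any continuous homogeneous piecewise linear functions on a tropical cycle.

\item The \emph{star} $\Sigma^\tau$ of a cone $\tau$ is the tropical fan in $W/\spn\tau$ formed by the images of the cones $\sigma\supset\tau$, with the same numbers $m_\sigma$. There is a surjective homomorphism $A(\Sigma)\to A(\Sigma^\tau)$, $a\mapsto a|_\tau$. In degree 1 it is obtained by subtracting a linear function so as to vanish on $\tau$, and passing to the quotient. The product $x_\tau a$ depends only on $a|_\tau$, and $\deg(x_\tau a)=\deg(a|_\tau)$.

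\item A function $\ell$, linear on the cones, is \emph{strictly convex} if for each cone $\tau$ there is $\lambda\in W^*$ such that $\ell-\lambda$ vanishes on $\tau$ and is positive on $\sigma\setminus\tau$ for all $\sigma\supset\tau$. The classes of such functions form an open convex cone $\ck(\Sigma)\subset A^1(\Sigma)$, which restricts into $\ck(\Sigma^\tau)$. We call $\Sigma$ \emph{projective} if it has a strictly convex function. In this case the closure of $\ck(\Sigma)$ contains every convex function on $W$ which is linear on the cones of $\Sigma$.

A subdivision $\Sigma'$ of $\Sigma$ is \emph{regular} if some function $\psi$ is convex on each cone of $\Sigma$ and has the cones of $\Sigma'$ as its domains of linearity there. If $\ell$ is strictly convex on $\Sigma$, then $\ell+\eps\psi$ is strictly convex on $\Sigma'$ for small $\eps>0$. Stellar subdivisions are regular.

The barycentric subdivision of an essential hyperplane arrangement is a complete projective simplicial fan. Using enough hyperplanes, one sees that every tropical cycle is the support of a projective simplicial fan which subdivides finitely many given cones in it. For the same reason, two fans with the same support have a common regular simplicial subdivision.

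\end{paragraphlist}

\section{Lefschetz fans.}\label{S:lefschetz}
\begin{paragraphlist}

\item In this section fans are simplicial, tropical, and projective, and $d=\dim\Sigma$. The arguments follow the pattern of \cite{mcmullen-93,ahk,adh,amini-piquerez}.

\begin{definition}
A fan $\Sigma$ is \emph{Lefschetz} if $(A(\Sigma^\tau),\ck(\Sigma^\tau))$ is a K\"ahler package for every cone $\tau$, including $\tau=0$.
\end{definition}

Put $a_k=\dim A^k(\Sigma)$ and $s_k=\sum_{j=0}^k(-1)^j(a_j-a_{j-1})$. For $k\le d/2$ consider the forms
$$Q(a,b)=\deg(ab\,\ell_1\cdots\ell_{d-2k})\quad\text{on }A^k(\Sigma).$$
Assume Poincar\'e duality. The mixed hard Lefschetz property says that these forms are non-degenerate whenever all $\ell_j\in\ck(\Sigma)$. In this case $A^k$ is the $Q$-orthogonal direct sum of $\ell_0A^{k-1}$ and the kernel of $\ell_0\ell_1\cdots\ell_{d-2k}$. On the first summand, $Q$ is the form attached to $\ell_0,\ell_0,\ell_1,\dots,\ell_{d-2k}$ in degree $k-1$. Hence the mixed Hodge--Riemann relations hold if and only if each $Q$ has signature $s_k$.

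Let us call $\ell\in A^1(\Sigma)$ \emph{polarizing} if Poincar\'e duality holds and, for each $k\le d/2$, the form attached to $\ell,\dots,\ell$ is non-degenerate of signature $s_k$. This is an open condition on $\ell$.

\begin{lemma}\label{L:local-global}
Assume that $A(\Sigma)$ satisfies Poincar\'e duality and that the stars of all rays are Lefschetz.
\begin{enumerate}
\item $A(\Sigma)$ has the mixed hard Lefschetz property.
\item If the closure of $\ck(\Sigma)$ contains a polarizing element, then $\Sigma$ is Lefschetz.
\end{enumerate}
\end{lemma}
{\bf Proof.} Let $k<d/2$, $a\in A^k$, and $a\,\ell_1\cdots\ell_{d-2k}=0$. Write $\ell_1=\sum_\rho c_\rho x_\rho$ with all $c_\rho>0$. Then
$$0=\sum_\rho c_\rho\,(-1)^k\deg\bigl((a^2\ell_2\cdots\ell_{d-2k})|_\rho\bigr).$$
By the Hodge--Riemann relations on $\Sigma^\rho$, each term is non-negative and vanishes only if $a|_\rho=0$. Hence $x_\rho a=0$ for all $\rho$, and $a=0$ by Poincar\'e duality. This proves part 1.

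It follows that the signature of $Q$ is constant on the convex set $\ck(\Sigma)^{d-2k}$. Under the assumption of part 2, the cone $\ck(\Sigma)$ itself contains a polarizing element, so this signature equals $s_k$. \qed

\begin{lemma}\label{L:product}
If $\Sigma$ is Lefschetz, then so is its product $\Sigma\times\RR$ with the complete fan on the line.
\end{lemma}
{\bf Proof.} The Chow ring of the product is $A(\Sigma)\otimes\RR[x]/(x^2)$. For $\ell\in\ck(\Sigma)$ the class $\ell+x$ is strictly convex. It is polarizing because the non-mixed hard Lefschetz property and Hodge--Riemann relations are preserved by tensor products (\cite{ahk}, \S 7). The stars of rays are $\Sigma$ and the fans $\Sigma^\rho\times\RR$. Now apply Lemma \ref{L:local-global} and induction on $d$. \qed

\item Next we show that the Lefschetz property belongs to the cycle.

\begin{proposition}\label{P:support}
Let two fans define the same tropical cycle. If one of them is Lefschetz, then so is the other.
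\end{proposition}
{\bf Proof.} We use induction on $d$. For $d\le1$ the two fans coincide. For $d\ge2$ it suffices to compare $\Sigma$ with a regular subdivision.

\underline{Step 1.} Let $\tilde\Sigma$ be the stellar subdivision of $\Sigma$ at $p=u+v$, where $u,v$ generate a two-dimensional cone $\tau$. Assume that one of the two fans is Lefschetz.

For each ray $\rho$ of $\Sigma$, the stars $\Sigma^\rho$ and $\tilde\Sigma^\rho$ define the same cycle. By induction both are Lefschetz, and hence so is $\Sigma^\tau$. The star $\tilde\Sigma^p$ defines, up to a linear isomorphism, the same cycle as $\Sigma^\tau\times\RR$. It is Lefschetz by Lemma \ref{L:product} and induction. Thus in both fans the stars of all rays are Lefschetz.

Let $x$ be the function of the new ray. The functions of $u,v$ on $\tilde\Sigma$ are $x_u-x$ and $x_v-x$, and their product is zero. Hence
$$x^2=(x_u+x_v)x-x_ux_v,\qquad A(\tilde\Sigma)=A(\Sigma)+xA(\Sigma).$$
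For $a\in A(\Sigma)$, the class $a|_p$ is the pull-back of $a|_\tau$ under the projection $\tilde\Sigma^p\to\Sigma^\tau$. Therefore $xa$ depends only on $a|_\tau$. Since $A^{d-1}(\Sigma^\tau)=0$, we get $\deg(xa)=0$ for $a\in A^{d-1}(\Sigma)$. Then the formula for $x^2$ gives $\deg(x^2a)=-\deg(a|_\tau)$ for $a\in A^{d-2}(\Sigma)$.

We obtain surjections
$$A^k(\Sigma)\oplus A^{k-1}(\Sigma^\tau)\to A^k(\tilde\Sigma),\qquad(a,b)\mapsto a+xb,$$
commuting with multiplication by $A(\Sigma)$. Under them the pairing of $\tilde\Sigma$ becomes the orthogonal sum of the pairing of $\Sigma$ and minus the pairing of $\Sigma^\tau$. The latter is non-degenerate, and $A(\Sigma)$ injects into $A(\tilde\Sigma)$. Hence these surjections are isomorphisms, and both fans satisfy Poincar\'e duality. Moreover $s_k(\tilde\Sigma)=s_k(\Sigma)-s_{k-1}(\Sigma^\tau)$.

Fix $\ell\in\ck(\Sigma)$. It lies in the closure of $\ck(\tilde\Sigma)$, and $\ell|_\tau$ is polarizing. By the above decomposition, $\ell$ is polarizing for $\Sigma$ if and only if it is polarizing for $\tilde\Sigma$. If $\Sigma$ is Lefschetz, Lemma \ref{L:local-global}(2) shows that $\tilde\Sigma$ is Lefschetz.

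Conversely, let $\tilde\Sigma$ be Lefschetz. By Lemma \ref{L:local-global}(1) the forms attached to $\ell$ are non-degenerate on $A(\Sigma)$, hence also on $A(\tilde\Sigma)$. Being a limit of polarizing elements of $A(\tilde\Sigma)$, the class $\ell$ is therefore polarizing for $\tilde\Sigma$, and so for $\Sigma$. By Lemma \ref{L:local-global}(2), $\Sigma$ is Lefschetz.

\underline{Step 2.} Consider the stellar subdivision at $p=v_1+\dots+v_r$, where $I=\{v_1,\dots,v_r\}$ generates a cone and $r\ge3$. Put $p'=v_1+v_2$. Subdividing at $p$ and then at $p'$ gives the same fan as subdividing at $p'$ and then at $p$. Indeed, in both cases the cone of $I$ is replaced by the cones generated by
$$(I\setminus\{v_j\})\cup\{p\}\quad\text{and}\quad(I\setminus\{v_i,v_j\})\cup\{p,p'\},\qquad j\le2<i.$$
Three of these four subdivisions take place in cones of dimension less than $r$. By induction on $r$, the proposition holds for every stellar subdivision.

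\underline{Step 3.} Let $\Sigma'$ be a regular subdivision of $\Sigma$, and let $R$ be the set of generators of its rays. We use the theory of secondary fans; see \cite{gkz}, Ch. 7, \S 2.

For $\eta\in\RR^R$, consider on each cone $\sigma\in\Sigma$ the largest convex homogeneous function not exceeding $\eta$ on $R\cap\sigma$. These functions agree on faces. They define a regular, hence projective, subdivision $\Sigma_\eta$. Both $\Sigma$ and $\Sigma'$ arise from open sets of $\eta$.

Let $C\subset R$ be a minimal linearly dependent set contained in a cone of $\Sigma$, with relation $\sum_{z\in C}c_zz=0$. It defines the wall $\sum c_z\eta_z=0$, and distinct sets define distinct walls. Away from the walls, $\Sigma_\eta$ is simplicial and locally constant. Join $\Sigma$ to $\Sigma'$ by a path which crosses one wall at a time.

Let $\eta$ be a crossing point on the wall of $C$, and write $C=C_+\sqcup C_-$ according to the signs of $c_z$. Record each cone of $\Sigma_\eta$ by the set of points of $R$ in it at which the above function equals $\eta$. Such a set is either independent, or has the form $C\sqcup L$ and satisfies no relation other than that of $C$. Cones of the first kind persist near $\eta$. A cone of the second kind is subdivided into the cones $(C\setminus\{z\})\sqcup L$, where $z\in C_+$ on one side of the wall and $z\in C_-$ on the other.

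If there are no cones of the second kind, the fan does not change. Otherwise, the fans on the two sides have the same stellar subdivision at
$$p=\sum_{z\in C_+}c_zz=\sum_{z\in C_-}|c_z|z.$$
Its cones through $p$ are generated by $\{p\}\cup(C\setminus\{z_+,z_-\})\cup L$ with $z_\pm\in C_\pm$. (Subdivision at an existing ray changes nothing.) It remains to apply Step 2. \qed

\item Let $f$ be a function linear on the cones of $\Sigma$. Let $\Delta$ be a subfan of $\Sigma$ which is either empty or a tropical fan of dimension $d-1$. Form the fan $\tilde\Sigma$ in $W\times\RR$ with generators $(u_\rho,f(u_\rho))$ and, if $\Delta\neq\emptyset$, $u_0=(0,-1)$. Its cones are the graphs $\tilde\sigma$ of $f$ over $\sigma\in\Sigma$ and the cones $\tilde\delta+\RR_{\ge0}u_0$ with $\delta\in\Delta$. Give the maximal ones the numbers $m_\sigma$ and $m_\delta$ respectively. If the result is balanced, we call $\tilde\Sigma$ a \emph{modification} of $\Sigma$ along $\Delta$.

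\begin{lemma}\label{L:modification}
The pull-back $A(\Sigma)\to A(\tilde\Sigma)$ preserves $\deg$. If $\Sigma$ is Lefschetz and $\Delta$ is Lefschetz or empty, then $\tilde\Sigma$ is Lefschetz.
\end{lemma}
{\bf Proof.} The pull-back of $x_\rho$ is the function $x_{\tilde\rho}$ of the corresponding ray. This gives the first claim. If the ray $u_0$ is present, the last coordinate equals $\sum f(u_\rho)x_{\tilde\rho}-x_0$. Hence the pull-back is onto. If $\Sigma$ satisfies Poincar\'e duality, it is therefore an isomorphism.

Let $\ell\in\ck(\Sigma)$. Its pull-back is strictly convex. At a cone $\tilde\delta+\RR_{\ge0}u_0$ this is immediate. At a cone $\tilde\tau$, add to $\ell-\lambda$ a small linear function vanishing on $\tilde\tau$ and positive on $u_0$. So $\ck(\tilde\Sigma)$ contains a polarizing element.

The star of $u_0$ is $\Delta$. The star of $\tilde\rho$ is a modification of $\Sigma^\rho$ along $\Delta^\rho$, the latter being empty if $\rho\notin\Delta$. We conclude by induction on $d$ and Lemma \ref{L:local-global}. \qed

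\end{paragraphlist}

\section{The tropical cycle of a valuated matroid.}\label{S:matroid}
\begin{paragraphlist}

\item In this section we prove Theorem \ref{T:matroid}. In logarithmic coordinates, the positive parts of the sets $X_B$ are the local tropical linear spaces studied by Rinc\'on \cite{rincon}. We prove directly what we need.

For $g\in B$ the number $c_B(g,b)$ is 1 if $g=b$ and 0 otherwise. Hence a point $w\in X_B$ satisfies $w_g^+=\max_bc_B(g,b)w_b^+$ for all $g\in E$. The coordinate projection $X_B\to\RR^B$ is a homeomorphism.

\begin{lemma}\label{L:exchange}
\begin{enumerate}
\item If $w\in X_\mu$, then $w_g^+\le\max_{b\in B}c_B(g,b)w_b^+$ for every basis $B$ and every $g\in E$.
\item Let $w\in X_B$, $b\in B$, and $e\notin B$. If $c_B(e,b)>0$ and $w_e=c_B(e,b)w_b$, then $w\in X_{B-b+e}$.
\end{enumerate}
\end{lemma}
{\bf Proof.} Let $w\in X_{B'}$ and $a\in B'$. Inequality (\ref{E:exchange}) for $B$ and $B'-a+g$ reads
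$$c_{B'}(g,a)\le\max_{b\in B}c_B(g,b)\,c_{B'}(b,a).$$
Multiplying by $w_a^+$ and maximizing over $a$, we get part 1.

For part 2 put $B'=B-b+e$, and let $w'$ be the point of $X_{B'}$ which agrees with $w$ on $B'$. One has $c_{B'}(b,e)=1/c_B(e,b)$, and $c_{B'}(b,a)=c_B(e,a)/c_B(e,b)$ for $a\in B-b$. Therefore
$$w'_b=\frac{1}{c_B(e,b)}\max\Bigl\{w_e,\ \max_{a\in B-b}c_B(e,a)w_a^+\Bigr\}=\frac{w_e}{c_B(e,b)}=w_b.$$
Thus $w$ and $w'$ agree on $B+e$. For $g\notin B+e$, part 1 applied to $(w,B')$ gives $w_g\le w_g'$. Applied to $(w',B)$, it gives the opposite inequality. \qed

\item Let $\Sigma$ be a fan with support $X_\mu$ in which each $X_B$ is a subfan.

\begin{proposition}\label{P:weights}
$\Sigma$ is a tropical fan with the following weight. For a $d$-set $B$, the $B$-th Pl\"ucker coordinate of $\omega_\sigma$ is $\pm\mu(B)$ if $B$ is a basis and $\sigma\subset X_B$, and is zero otherwise.
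\end{proposition}
{\bf Proof.} Let $\sigma\subset X_B$ be a maximal cone. On a suitable open subset of $\sigma$, each coordinate $w_g$ with $g\notin B$ either vanishes or equals $c_B(g,b)w_b>0$ for a fixed $b$. Hence $\spn\sigma$ has a basis $(u_b)_{b\in B}$ of vectors with disjoint supports, where $u_b$ has coordinate $c_B(g,b)$ at each point $g$ of its support. These supports depend only on $\sigma$. Put
$$\omega_\sigma=\pm\mu(B)\bigwedge_{b\in B}u_b,$$
with the sign given by the orientation of $\sigma$. The $B'$-th coordinate of $\omega_\sigma$ is non-zero exactly when $B'$ has one element in each support. This is the case if $\sigma\subset X_{B'}$.

Conversely, let $g\ne b$ lie in the support of $u_b$. By Lemma \ref{L:exchange}(2), $\sigma\subset X_{B-b+g}$. The corresponding coordinate of $\omega_\sigma$ is $\pm\mu(B)c_B(g,b)=\pm\mu(B-b+g)$. Repeating this step, we reach every $B'$ with one element in each support. So $\omega_\sigma$ has the stated coordinates.

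Let $\tau$ be a cone of dimension $d-1$. Only the cones $\sigma\subset X_B$ contribute to the $B$-th coordinate of $\sum_{\sigma\supset\tau}\omega_\sigma$. If there are any, there are exactly two, and they project to opposite sides of the image of $\tau$ in $\RR^B$. Their contributions cancel. \qed

\item An element $e\in E$ is a loop if it lies in no basis, and a coloop if it lies in all bases. If $e$ is not a coloop, the deletion $\mu\backslash e$ is the restriction of $\mu$ to subsets of $E-e$. If $e$ is not a loop, the contraction is $(\mu/e)(T)=\mu(T+e)$. Both are valuated matroids on $E-e$.

Directly from the definitions, $X_\mu=X_{\mu\backslash e}\times\{0\}$ if $e$ is a loop, and $X_\mu=X_{\mu/e}\times\RR$ if $e$ is a coloop.

\begin{proposition}\label{P:deletion}
Let $e$ be neither a loop nor a coloop. Then $X_{\mu/e}\subset X_{\mu\backslash e}$, and for suitable projective simplicial fans $X_\mu$ is a modification of $X_{\mu\backslash e}$ along $X_{\mu/e}$ by the function
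$$f(w)=\min_{B\not\ni e}\ \max_{b\in B}c_B(e,b)w_b^+\ \ge0.$$
\end{proposition}
{\bf Proof.} By Lemma \ref{L:exchange}(1), the union of the sets $X_B$ with $e\notin B$ is the graph of $f$ over $X_{\mu\backslash e}$.

Now let $e\in B$. Let $w$ belong to the piece of $X_{\mu/e}$ given by the basis $B-e$. The points of $X_B$ which agree with $w$ on $B-e$ form a curve $\gamma(t)$, $t\in\RR$, where
$$\gamma(t)_e=t,\qquad\gamma(t)_g=\max\{w_g,\ c_B(g,e)t^+\}\quad\text{for }g\notin B.$$
Since $e$ is not a coloop, $c_B(g,e)>0$ for some $g\notin B$. Among these, choose $g$ minimizing $t_0=w_g/c_B(g,e)\geq 0$.

For $t\le t_0$ one has $\gamma(t)=(w,t)$. For $t\ge t_0$ one has $\gamma(t)_g=c_B(g,e)t$. By Lemma \ref{L:exchange}(2), $\gamma(t)$ then lies in $X_{B-e+g}$, hence on the graph of $f$. Taking $t=t_0$, we get $w\in X_{\mu\backslash e}$ and $t_0=f(w)$. Thus
$$X_\mu=\{(w,f(w))\mid w\in X_{\mu\backslash e}\}\cup\{(w,t)\mid w\in X_{\mu/e},\ t\le f(w)\}.$$

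Choose a projective simplicial fan on $X_{\mu\backslash e}$ such that $f$ is linear on its cones and all pieces of $X_{\mu\backslash e}$ and $X_{\mu/e}$ are subfans. The weights in the definition of a modification agree with those of Proposition \ref{P:weights}. Indeed, on a cone contained in $X_B$ both have $B$-th coordinate $\pm\mu(B)$. \qed

\item {\bf Proof of Theorem \ref{T:matroid}.} We show by induction on $|E|$ that every projective simplicial fan on $X_\mu$ is Lefschetz. By Proposition \ref{P:support} it suffices to find one such fan. The case $E=\emptyset$ is trivial, and loops change nothing. For a coloop use Lemma \ref{L:product}. Otherwise use Proposition \ref{P:deletion} and Lemma \ref{L:modification}.

It remains to compute the degree. If $e$ is a loop, then $y_e=0$ on $X_\mu$. Otherwise, the above descriptions give an equality of weighted sets
\begin{equation}\label{E:negative}
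X_\mu\cap\{w_e<0\}=X_{\mu/e}\times\RR_{<0}.
\end{equation}
The function $y_e$ differs from $(-w_e)^+$ by a linear function. Applying (\ref{E:divisor}) to $(-w_e)^+$, we obtain
\begin{equation}\label{E:contraction}
y_e\cdot X_\mu=X_{\mu/e}\times\{0\}.
\end{equation}
Iteration gives $\deg(y_{e_1}\cdots y_{e_d})=\mu(e_1,\dots,e_d)$. \qed

\begin{remark}
The $y_e$ are convex, so the decomposition theorem of Amini, Huh, and Larson \cite{ahl} applies to $A(\Sigma)$ as a module over the subalgebra they generate. By that theorem, an indecomposable summand containing 1 satisfies Poincar\'e duality, the hard Lefschetz property, and the Hodge--Riemann relations for each $\sum c_ey_e$ with all $c_e>0$. This is a valuated version of the intersection cohomology module of a matroid \cite{bhmpw2}. We will not use it.
\end{remark}

\end{paragraphlist}

\section{Mixed volumes.}\label{S:mixed}
\begin{paragraphlist}

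\item In this section we prove Theorem \ref{T:mixed}. Let $S=(v_e)_{e\in E}$ be a finite spanning family in $V$. Let $\mu(B)=|\det(v_b)_{b\in B}|$, and write $X_S=X_\mu$. For $N\in\cn(V)$ put $N_S=(N(v_e))_{e\in E}$. If $v_e\neq 0$, then $\mu/e$ is given by the image of the family in $V/\FF v_e$.

\begin{lemma}\label{L:seminorms}
A point $w\in\RR^E$ lies in $X_S$ if and only if $w^+=N_S$ for some $N\in\cn(V)$ and the vectors $v_e$ with $w_e<0$ are linearly independent.
\end{lemma}
{\bf Proof.} By Cramer's rule, $c_B(g,b)$ is the absolute value of the $b$-th coordinate of $v_g$ in the basis $B$. If $w\in X_B$, then $w^+=N_S$ for the seminorm $N(\sum a_bv_b)=\max_b|a_b|w_b^+$. Negative coordinates of $w$ can occur only in $B$.

Conversely, assume first that $w=N_S$. There is a basis $B$ which maximizes $\mu(B)/\prod_{b\in B}(w_b+\eps)$ for a sequence of $\eps\to0$. Comparing $B$ with $B-b+g$, we get $c_B(g,b)(w_b+\eps)\le w_g+\eps$. Hence $\max_bc_B(g,b)w_b\le w_g$. The ultrametric inequality gives the opposite bound, so $w\in X_B$.

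If $w_e<0$ for some $e$, then $N$ descends to $V/\FF v_e$. In this case use (\ref{E:negative}) and induction on $n$. \qed

\item Finitely many polytopes can be written in terms of a single family $S$:
$$h_K(N)=H(N_S),\qquad H(w)=\max_{m\in P}\sum_em_ew_e,$$
where $P\subset\RR_{\ge0}^E$ is an ordinary polytope. Put $\hat h_K(w)=H(w^+)$. This is a convex piecewise linear function on $\RR^E$. By Lemma \ref{L:seminorms}, its restriction to $X_S$ depends only on $h_K$, and depends on it linearly and monotonically. Define
$$\MV(K_1,\dots,K_n)=\frac1{n!}\deg_{X_S}(\hat h_{K_1}\cdots\hat h_{K_n}).$$
By Proposition \ref{P:deletion} and Lemma \ref{L:modification}, this number does not change when a vector is added to $S$. Hence it is independent of $S$.

Symmetry and multilinearity are clear. The 1-weight $\hat h_{K_2}\cdots\hat h_{K_n}\cdot X_S$ is non-negative by convexity, and
$$n!\,\MV(K_1,\dots,K_n)=\sum_\rho m_\rho\hat h_{K_1}(u_\rho).$$
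So $\MV$ is non-negative and monotone. The formula for segments is part of Theorem \ref{T:matroid}, and property 2 is (\ref{E:contraction}).

\item Let us prove property 4 for polytopes. Choose a projective simplicial fan $\Sigma$ on $X_S$ on whose cones all $\hat h_{K_j}$ are linear. For $\ell_3,\dots,\ell_n\in\ck(\Sigma)$, the form $Q(a,b)=\deg(ab\,\ell_3\cdots\ell_n)$ on $A^1(\Sigma)$ has exactly one positive eigenvalue, by Theorem \ref{T:matroid}. It is positive on $\ck(\Sigma)$. Hence $Q(a,b)^2\ge Q(a,a)Q(b,b)$ for $a,b\in\ck(\Sigma)$. The classes $\hat h_{K_j}$ lie in the closure of $\ck(\Sigma)$, and we pass to the limit.

\item The polytope $C=\conv\{[\mathbf e_1],\dots,[\mathbf e_n]\}$ has support function $\|N\|$. Suppose that $|h_K-h_{K'}|\le\eps h_C$ and that all $h_{K_j}\le rh_C$. By monotonicity,
$$|\MV(K,K_2,\dots,K_n)-\MV(K',K_2,\dots,K_n)|\le\eps r^{n-1}\vol(C).$$
Therefore $\MV$ extends by continuity to all convex bodies, and properties 1, 2, and 4 persist. We extend $\deg=n!\,\MV$ multilinearly to differences of support functions.

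\item It remains to prove property 3. By property 2, a mixed volume containing $[v]$ depends only on the projections of the other bodies. This gives condition 2 of Definition \ref{D:valuation}.

For bodies $K,K'$ put $h=\max\{h_K,h_{K'}\}$, the support function of $\conv(K\cup K')$. Let $f=h-h_K$ and $g=h-h_{K'}$. Then $fg=0$ as a function. For $n\geq 2$ we claim that
\begin{equation}\label{E:disjoint}
\deg(fg\,h_{K_3}\cdots h_{K_n})=0.
\end{equation}
For polytopes this holds because the corresponding product vanishes on $X_S$, and hence in the Chow ring. The general case follows by approximating all the bodies by polytopes.

Assume now that $K\cup K'$ is convex. Any line segment joining a point of $K$ to a point of $K'$ meets $K\cap K'$. Hence
\begin{equation}\label{E:min}
h_{K\cap K'}=\min\{h_K,h_{K'}\}=h-f-g.
\end{equation}
The polynomial $h^i+(h-f-g)^i-(h-f)^i-(h-g)^i$ in the variables $h,f,g$ is divisible by $fg$. So (\ref{E:disjoint}) gives condition 1 of Definition \ref{D:valuation}. Theorem \ref{T:mixed} is proved.

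\end{paragraphlist}

\section{The polytope algebra.}\label{S:polytope}
\begin{paragraphlist}

\item A \emph{type} is a pair $(S,\Theta)$. Here $S=(v_e)_{e\in E}$ is a finite spanning family of non-zero vectors, and $\Theta$ is a projective simplicial fan with support $\RR^E_{\ge0}$ such that:
\begin{itemize}
\item any set of pairwise adjacent rays of $\Theta$ generates a cone of $\Theta$;
\item $X_S\cap\RR_{\ge0}^E$ is the support of a subfan $\Sigma_+$, and $\Sigma_+$ contains every cone of $\Theta$ all of whose rays it contains.
\end{itemize}
Once $X_S\cap\RR_{\ge0}^E$ supports a subfan, a barycentric subdivision ensures both conditions.

Let $PL(\Theta)$ be the space of functions linear on the cones of $\Theta$. Let $U\subset PL(\Theta)$ consist of the strictly convex functions whose linear pieces on the maximal cones have positive coefficients. This is an open convex cone. It is non-empty, since one can add a large multiple of $\sum w_e$ to any strictly convex function.

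For $H\in\overline U$ put
$$P_H=\{m\in\RR^E_{\ge0}\mid\langle m,u_\rho\rangle\le H(u_\rho)\text{ for all rays }\rho\in\Theta\}.$$
Let $K_H$ be the image of $P_H$ under $m\mapsto\sum m_e[v_e]$. Then $h_{K_H}(N)=H(N_S)$. We call $K_H$ a polytope of type $(S,\Theta)$, and call it \emph{simple} if $H\in U$. Up to equivalence, any finitely many polytopes have a common type: choose $\Theta$ so that their functions $H$ are linear on its cones.

\item Let $\mathbf 1_e$, $e\in E$, be the standard basis of $\RR^E$. Consider the cones
$$\sigma-\sum_{e\in I}\RR_{\ge0}\mathbf 1_e,$$
where $\sigma\in\Sigma_+$, the vectors $v_e$ with $e\in I$ are independent, and $w_e=0$ on $\sigma$ for all $e\in I$. By Lemma \ref{L:seminorms} these cones form a simplicial fan $\Sigma$ with support $X_S$.

\begin{lemma}\label{L:ample}
The map $PL(\Theta)\to A^1(\Sigma)$ sending $H$ to the class of $H(w^+)$ is onto. It maps $U$ into $\ck(\Sigma)$.
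\end{lemma}
{\bf Proof.} Any function linear on the cones of $\Sigma$ can be made to vanish on all $-\mathbf 1_e$ by subtracting a linear function. It then has the form $H(w^+)$.

Let $H\in U$, and take the cone of $\Sigma$ given by $(\sigma,I)$. Let $\lambda_0$ be the linear piece of $H$ on a maximal cone of $\Theta$ containing $\sigma$. Let $\lambda_1$ be a linear function exhibiting the strict convexity of $H$ at $\sigma$. For small $\eps>0$, the function $\lambda=(1-\eps)\lambda_0+\eps\lambda_1$ has positive coefficients and also exhibits strict convexity at $\sigma$.

Let $\lambda'$ be obtained from $\lambda$ by setting the coefficients with $e\in I$ to zero. Then $H(w^+)-\lambda'$ vanishes on our cone. It is positive on the adjacent rays of $\Sigma_+$, since their coordinates in $I$ vanish. It is also positive on $-\mathbf 1_e$ for $e\notin I$. \qed

\item {\bf Proof of Theorem \ref{T:polytope}.} Let $(S,\Theta)$ be a common type of $K_1,\dots,K_r$. Let $A\subset\Pi(V)$ be the subalgebra generated by the polytopes of this type. Since $U$ spans $PL(\Theta)$, both $A$ and $A(\Sigma)$ are quotients of $\mathrm{Sym}\,PL(\Theta)$.

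Suppose that a polynomial vanishes in $A(\Sigma)$. For any $S'\supset S$, its pull-back vanishes in the Chow ring of every sufficiently fine fan on $X_{S'}$. Hence it pairs to zero with all products of polytopes, i.e., it vanishes in $\Pi(V)$. Thus we have a surjection $A(\Sigma)\to A$ which preserves $\deg$. It is injective by Poincar\'e duality in $A(\Sigma)$.

Let $\ck$ be the image of $U$. By Lemma \ref{L:ample}, it is an open convex subcone of $\ck(\Sigma)$. Its closure contains the classes of the $K_j$. Now apply Theorem \ref{T:matroid}. \qed

\end{paragraphlist}

\section{Valuations.}\label{S:valuations}
\begin{paragraphlist}

\item Fix a type $(S,\Theta)$ and keep the notation of Section \ref{S:polytope}. Identify $PL(\Theta)$ with the space of linear forms in the variables $x_\rho$, $\rho\in\Theta$. In particular $w_e=\sum_\rho w_e(u_\rho)x_\rho$.

\begin{lemma}\label{L:presentation}
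The kernel of $\mathrm{Sym}\,PL(\Theta)\to A(\Sigma)$ is generated by the following elements:
\begin{enumerate}
\item $x_\rho$, where $\rho\notin\Sigma_+$;
\item $x_\rho x_{\rho'}$, where $\rho\ne\rho'$ are not adjacent in $\Theta$;
\item $w_ex_\rho$, where $w_e(u_\rho)>0$.
\end{enumerate}
\end{lemma}
{\bf Proof.} The ring $A(\Sigma)$ is generated by the $x_\rho$ with $\rho\in\Sigma_+$ and by the functions $z_e$ of the rays $-\mathbf 1_e$. The linear relations say that $z_e$ equals the image of $w_e\in PL(\Theta)$. By the definition of a type, the monomial relations are those in 2 and 3, together with $\prod_{e\in I}z_e=0$ for minimal linearly dependent sets $I$.

The last relations follow from the others. Indeed, fix $e\in I$ and substitute $z_e=\sum_{\rho\in\Sigma_+}w_e(u_\rho)x_\rho$. By Lemma \ref{L:seminorms}, $u_\rho=N_S$ for a seminorm $N$. If $N(v_e)>0$, then $N(v_g)>0$ for some $g\in I-e$, so $z_gx_\rho=0$. \qed

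\begin{proposition}\label{P:universal}
For every $\phi\in\VAL(V)$ there is a linear map $\Phi\colon A(\Sigma)\to\CC$ such that
$$\phi(K_H)=\sum_{i=0}^n\frac{\Phi(H^i)}{i!}\qquad\text{for all }H\in\overline U.$$
\end{proposition}
{\bf Proof.} The function $F(H)=\phi(K_H)$ is continuous on $\overline U$. The algebra $\mathrm{Sym}\,PL(\Theta)$ acts on distributions on $U$ by differential operators with constant coefficients. Let us check that the generators from Lemma \ref{L:presentation} annihilate $F$.

If $\rho\notin\Sigma_+$, adding a multiple of $x_\rho$ to $H$ does not change $h_{K_H}$. This settles the first family.

Let $\rho,\rho'$ be non-adjacent. By strict convexity, $H(u_\rho+u_{\rho'})<H(u_\rho)+H(u_{\rho'})$. Hence, for small $s,t>0$, no point $m\in P_{H+sx_\rho+tx_{\rho'}}$ satisfies both $\langle m,u_\rho\rangle>H(u_\rho)$ and $\langle m,u_{\rho'}\rangle>H(u_{\rho'})$. It follows that
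$$K_{H+sx_\rho}\cup K_{H+tx_{\rho'}}=K_{H+sx_\rho+tx_{\rho'}}.$$
By (\ref{E:min}), the intersection of these two bodies is equivalent to $K_H$. So
$$F(H+sx_\rho+tx_{\rho'})-F(H+sx_\rho)-F(H+tx_{\rho'})+F(H)=0.$$
This holds for small $s,t$ locally uniformly in $H$, which settles the second family.

Finally, $K_{H+sw_e}$ is equivalent to $K_H+s[v_e]$. If $w_e(u_\rho)>0$, then $x_\rho$ vanishes on the face $\{w_e=0\}$ of the orthant. Hence $K_H$ and $K_{H+tx_\rho}$ have equivalent images in $V/\FF v_e$. By condition 2 of Definition \ref{D:valuation}, the corresponding second difference of $F$ vanishes. This settles the third family.

Since $A^k(\Sigma)=0$ for $k>n$, all derivatives of $F$ of order $n+1$ vanish. Thus $F$ is a polynomial on $U$. Put $\Phi(a)=(a(\partial)F)(0)$, where $F$ now denotes this polynomial. Then $\Phi$ factors through $A(\Sigma)$. The claim follows from Taylor's formula and continuity. \qed

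\item {\bf Proof of Theorem \ref{T:hadwiger}.} By Proposition \ref{P:universal}, $t\mapsto\phi(tK)$ is a polynomial of degree at most $n$ for every polytope $K$. By continuity the same is true for every body. Its coefficients are fixed linear combinations of the numbers $\phi(jK)$, $j=0,\dots,n$, so they are valuations. This proves part 1.

If $\phi$ is $n$-homogeneous, then $\phi(K_H)=\Phi(H^n)/n!$. The space $A^n(\Sigma)$ is one-dimensional, so $\phi=c\cdot\vol$ on the polytopes of a given type. Any polytope has a common type with $[\mathbf e_1]+\dots+[\mathbf e_n]$, whose volume is positive. Hence $c$ is the same for all polytopes, and part 2 follows by continuity.

By Poincar\'e duality, $\Phi(b)=\deg(ab)$ for some $a\in A(\Sigma)\otimes\CC$. The element $a$ is a polynomial in classes of polytopes. This proves part 3. \qed

\end{paragraphlist}

\section{Comparison with $Val^\infty(V)$.}\label{S:comparison}
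\begin{paragraphlist}

\item In this section $\FF$ is a local field. Put $\Lambda=\co\mathbf e_1+\dots+\co\mathbf e_n$ and assume that $\det(\mathbf e_1,\dots,\mathbf e_n)=1$. The map $v\mapsto[v]$ is continuous. Hence $\Kl\,\phi$ is indeed a continuous section, and it is smooth if $\phi$ has an open stabilizer.

For $\alpha=v_1\wedge\dots\wedge v_k$ define
$$\Psi_\alpha(K)=\frac{n!}{(n-k)!}\,\MV(K[n-k],[v_1],\dots,[v_k]).$$
By Theorem \ref{T:mixed}(2), this is zero if $\alpha=0$. Otherwise it is the volume of the image of $K$ in $V/\spn\{v_1,\dots,v_k\}$ with respect to the form $\xi_\alpha=\det(\alpha\wedge\cdot)$. In particular $\Psi_{c\alpha}=|c|\Psi_\alpha$, and
$$\psi_\alpha:=\Kl\,\Psi_\alpha=|\xi_\alpha|.$$
For $L\in Gr_k^V$ let $\alpha_L$ be the wedge of a basis of $L\cap\Lambda$. It is defined up to a unit of $\co$.

Call a complex measure on $Gr_k^V$ smooth if it is invariant under an open subgroup of $GL(\Lambda)$. The orbits of such a subgroup are open. Hence smooth measures are those with locally constant density with respect to the $GL(\Lambda)$-invariant measure.

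\item We need three facts about $Val^\infty(V)$. The first is the bijectivity of the sine transform (\cite{alesker-non-arch}, Proposition 8.3; \cite{alesker-towards}, Proposition 6.3). It says that every element of $Val^\infty_{n-k}(V)$ equals $\int\psi_{\alpha_L}\,dm(L)$ for a unique smooth measure $m$ on $Gr_k^V$.

The second is the formula for the product of two such integrals:
\begin{equation}\label{E:product}
\int|\xi_\alpha|\,dm\ \cdot\int|\xi_{\alpha'}|\,dm'=\iint|\xi_\alpha\wedge\xi_{\alpha'}|\,dm\,dm'.
\end{equation}
In complementary degrees this is formula (14.1) of \cite{alesker-non-arch}; see also \cite{alesker-towards}, \S 11. For degrees $i,j$ with $i+j<n$ it follows by restriction to $(i+j)$-dimensional subspaces. Indeed, restriction is an algebra homomorphism (\cite{alesker-mixed}, Lemma 6.1), and it turns each of the two integrals into an integral against a smooth measure.

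The third fact is that the Fourier transform takes the product to the convolution \cite{alesker-non-arch}. By its construction, which replaces a subspace by its annihilator, it sends $|\alpha|\in Val_k(V^\vee)$ to $\psi_\alpha\in Val_{n-k}(V)$. Here we use $|\det|$ to trivialize the line of Lebesgue measures on $V$. Hence (\ref{E:product}) for $V^\vee$ gives
\begin{equation}\label{E:convolution}
\int\psi_\alpha\,dm\ \ast\int\psi_{\alpha'}\,dm'=\iint\psi_{\alpha\wedge\alpha'}\,dm\,dm'.
\end{equation}

\item {\bf Proof of Theorem \ref{T:comparison}.} Let $\mathcal C$ be the span of the valuations $\int\Psi_{\alpha_L}\,dm(L)$, where $m$ is a smooth measure on one of the Grassmannians. These are valuations with open stabilizer, by Theorem \ref{T:mixed} and the Lipschitz estimate in Section \ref{S:mixed}. By the first fact, $\Kl\colon\mathcal C\to Val^\infty(V)$ is an isomorphism. This gives
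$$\VAL^\infty(V)=\mathcal C\oplus\bigl(\ker\Kl\cap\VAL^\infty(V)\bigr).$$

We will use the following observation. Let $m$ be a compactly supported measure on decomposable $k$-vectors modulo units, invariant under an open subgroup of $GL(\Lambda)$. Then $\int\Psi_\alpha\,dm(\alpha)\in\mathcal C$. Indeed, write $\alpha=c\,\alpha_L$ and push the measure $|c|\,dm$ forward to the Grassmannian.

Let $Z=\int[v]\,dm(v)$ be a smooth zonoid. By multilinearity and continuity,
\begin{equation}\label{E:steiner}
\phi_Z=\sum_{k=0}^n\frac1{k!}\int\Psi_{v_1\wedge\dots\wedge v_k}\,dm(v_1)\cdots dm(v_k).
\end{equation}
So $\phi_Z\in\mathcal C$. The span of the $\phi_Z$ is $GL(V)$-invariant. It is graded, since $Z$ can be dilated. It is non-zero in each degree, by (\ref{E:steiner}) with $m\neq 0$. Each $Val_i^\infty(V)$ is irreducible, so this span equals $\mathcal C$.

By (\ref{E:convolution}) and (\ref{E:steiner}), $\Kl\,\phi_Z$ is the convolution exponential of $\int\psi_v\,dm(v)$. Hence $\phi_Z\ast\phi_{Z'}=\phi_{Z+Z'}$.

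Finally, expand $\vol_{V\times V}(\Delta K+j_1Z+j_2Z')$ in $Z$ and $Z'$ as in (\ref{E:steiner}). Let $\alpha,\alpha'$ be non-zero multivectors spanning subspaces $L,L'$. The corresponding integrand is the volume of the image of $K$ under $V\to V/L\times V/L'$.

If this map is not onto, the volume is zero. Indeed, a body in a proper subspace is dominated by a zonotope in that subspace, and such a zonotope has volume zero. If the map is onto, the volume equals $\Psi_\beta(K)$, where $\xi_\beta=\xi_\alpha\wedge\xi_{\alpha'}$. By the above observation the resulting valuation belongs to $\mathcal C$. By (\ref{E:product}) its image under $\Kl$ is $\Kl\,\phi_Z\cdot\Kl\,\phi_{Z'}$. \qed

\begin{remark}\label{R:odd}
Let $n\ge2$, and let $N_0$ be the norm $\max_i|x_i|$ in the basis $\mathbf e_1,\dots,\mathbf e_n$. Then $K\mapsto h_K(N_0)$ is a $GL(\Lambda)$-invariant element of $\VAL_1(V)$. The element of $\mathcal C$ with the same image under $\Kl$ is the mean width $c\int h_K(|\xi|)\,d\xi$. Here $d\xi$ is the invariant probability measure on covectors of norm 1, and $c^{-1}=\int|\xi(\mathbf e_1)|\,d\xi<1$. On $\conv\{[\mathbf e_1],\dots,[\mathbf e_n]\}$ these two valuations take the values 1 and $c$. So their difference is a non-zero element of $\ker\Kl$.
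\end{remark}

\end{paragraphlist}

\section{Mixed volumes and the Carlitz module.}\label{S:carlitz}
\begin{paragraphlist}

\item Real mixed volumes count solutions of generic equations on an algebraic torus. We conclude by showing that for $\FF=\FF_q((1/T))$ the place of the torus is taken by a power of the Carlitz module.

Let $R=\FF_q[T]$ and $|a|=q^{\deg a}$. Let $k$ be an algebraically closed field containing $R$. The Carlitz module is the $\FF_q$-algebra homomorphism $a\mapsto\gamma_a$ from $R$ to $\FF_q$-linear polynomials under composition, defined by $\gamma_T(x)=Tx+x^q$. For $a\ne0$ the degree of $\gamma_a$ is $|a|$. For $v=(a_1,\dots,a_n)\in R^n$ and $x\in k^n$ put $\gamma_v(x)=\sum_j\gamma_{a_j}(x_j)$.

\begin{theorem}
Let $S=(v_e)_{e\in E}$ be a finite family of non-zero vectors in $R^n$. Let $M_1,\dots,M_n\subset\ZZ^E_{\ge0}$ be non-empty finite sets, closed under decreasing the coordinates. Put $K_j=\conv\{\sum_em_e[v_e]\mid m\in M_j\}$. Then for generic $a_{j,m}\in k$ the system
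$$\sum_{m\in M_j}a_{j,m}\prod_{e\in E}\gamma_{v_e}(x)^{m_e}=0,\qquad j=1,\dots,n,$$
has $n!\,\MV(K_1,\dots,K_n)$ solutions in $k^n$, counted with multiplicities.
\end{theorem}
{\bf Proof.} We may assume that $S$ contains the standard basis. For each minimal dependent set $I\subset E$ fix a non-trivial relation $\sum_{e\in I}a_ev_e=0$ with $a_e\in R$. Choose $c\in k^E$ such that $\sum_{e\in I}\gamma_{a_e}(c_e)\ne0$ for all these relations.

The functions $z_e=\gamma_{v_e}(x)-c_e$ imbed $k^n$ into $k^E$. Let $Y$ be the intersection of the image with the torus. The span of the monomials from $M_j$ is invariant under translations and contains the constants. So we may replace $\gamma_{v_e}(x)$ by $z_e$ in the system, and the solutions of a generic system lie in $Y$.

Let $\mathrm{Trop}\,Y$ be the set of points $w=(\log|z_e|)_{e\in E}$, where $z$ runs over the points of $Y$ in valued extensions of the trivially valued field $k$. We use three standard facts (\cite{maclagan-sturmfels}, Ch. 3 and 6; \cite{sturmfels-tevelev}):
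\begin{itemize}
\item $\mathrm{Trop}\,Y$ is a tropical cycle of dimension $n$;
\item a coordinate projection which is birational on $Y$ pushes this cycle forward to $\RR^n$ with multiplicity 1;
\item the number of solutions equals the degree, on this cycle, of the product of the functions $\max_{m\in M_j}\langle m,w\rangle$.
\end{itemize}
By the assumption on $M_j$, these functions are the $\hat h_{K_j}$. So it suffices to show that $\mathrm{Trop}\,Y=X_S$ as cycles.

For a point $x$ over a valued extension put $N(v)=(\log|\gamma_v(x)|)^+$ for $v\in R^n$. This function is ultrametric. It satisfies $N(av)=|a|N(v)$, because $\gamma_a$ has degree $|a|$ and its non-zero coefficients have absolute value 1. Hence it extends to a seminorm on $\FF_q(T)^n$, and $w^+=N_S$.

For each $I$ as above one has
$$\sum_{e\in I}\gamma_{a_e}(z_e)=-\sum_{e\in I}\gamma_{a_e}(c_e),$$
and the right hand side has absolute value 1. So it is impossible that $|z_e|<1$ for all $e\in I$. By Lemma \ref{L:seminorms}, applied over $\FF_q(T)$, we get $\mathrm{Trop}\,Y\subset X_S$.

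By Poincar\'e duality in Theorem \ref{T:matroid}, the $n$-weights on $X_S$ form a one-dimensional space. Thus $\mathrm{Trop}\,Y$ is a multiple of $X_S$. Projecting to the coordinates of the standard basis, we see that the multiple is 1. \qed

\end{paragraphlist}

\end{document}
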